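\documentclass[reqno,12pt,letterpaper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Fr}{Fr}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\title[Betti Number Inequalities under Covering Maps]{Betti Number Inequalities under Covering Maps and the Davis--Okun Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Davis and Okun conjectured that a group acting properly on a contractible $n$-manifold has vanishing $\ell^2$-Betti numbers above degree $n/2$. We prove this for every right-angled Coxeter group in the top degree of its Davis complex, and in all degrees when the nerve is a barycentric subdivision. In particular, the Singer conjecture holds for the groups defined by barycentric subdivisions of spheres of any dimension. These results come from an inequality for mod $2$ Betti numbers under covering maps.
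\end{abstract}

\maketitle

\section{Introduction}

Several old questions about face numbers of simplicial complexes have recently been answered by linear algebra with generic coefficients, among them the $g$-conjecture for spheres \cite{Ad,PP,KX}. The answers rest on vanishing theorems: a complex that lies in a sphere carries no generic stresses above the middle degree. The topology of aspherical manifolds has a conjectural vanishing theorem of the same shape.

\begin{conj}[Davis--Okun \cite{DO1}] \label{conj:DO}
If a discrete group $\Gamma$ acts properly on a contractible $n$-manifold, then its $\ell^2$-Betti numbers satisfy $b_j^{(2)}(\Gamma)=0$ for all $j>n/2$.
\end{conj}

This generalizes the Singer conjecture, which says that the $\ell^2$-Betti numbers of a closed aspherical manifold vanish outside the middle degree. Davis and Okun were led to it by \emph{right-angled Coxeter groups}. A flag complex $L$ of dimension $m-1$ determines such a group $W_L$, which acts properly on a contractible $m$-dimensional cube complex, its \emph{Davis complex}. If $L$ is a sphere, then the Davis complex is a manifold, and the Singer conjecture predicts that $b_j^{(2)}(W_L)=0$ for $j\ne m/2$. For general $L$, the top number $b_m^{(2)}(W_L)$ is expected to obstruct embeddings of $L$ in $S^{2m-2}$.

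In \cite{DO1}, Davis and Okun prove the first prediction for $m\le4$ and the second for graphs. In \cite{DO2} they prove the first for barycentric subdivisions with $m=6$ and $m=8$. Avramidi, Okun, and Schreve \cite{AOS2} prove it for barycentric subdivisions of boundaries of simplices, and for barycentric subdivisions of triangulations of odd-dimensional spheres. For right-angled Artin groups, the top-degree case of Conjecture~\ref{conj:DO} is due to Avramidi, Davis, Okun, and Schreve \cite{ADOS}. To our knowledge, the top-degree case for right-angled Coxeter groups has remained open, as has the Singer conjecture for barycentric subdivisions of even-dimensional spheres. We settle both.

\begin{thm} \label{summarythm}
Let $L$ be a flag complex of dimension $m-1\ge0$.
\begin{enumerate}
\item If $W_L$ acts properly on a contractible manifold of dimension less than $2m$, then $b_m^{(2)}(W_L)=0$.
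\item If $L$ embeds in $S^{2m-2}$, then $b_m^{(2)}(W_L)=0$.
\item If $L$ is the barycentric subdivision of a regular CW complex, then $W_L$ satisfies Conjecture~\ref{conj:DO} in all degrees. If $L$ is also a sphere, then $b_j^{(2)}(W_L)=0$ for all $j\ne m/2$.
\end{enumerate}
\end{thm}

We do not prove Conjecture~\ref{conj:DO} below the top degree for arbitrary $L$.

All three parts follow from a statement about finite complexes. In Section~\ref{sec:prelim} we attach to any simplicial complex $L$ a sequence of finite quotients $G_i$ of $W_L$, and a tower of covering maps $\cdots\to X_2\to X_1$, where $X_i$ is a cube complex with vertex set $G_i$. We write $b_j$ for Betti numbers over $\F_2$.

\begin{thm} \label{mainthm}
Let $m\ge1$, and let $L$ be a simplicial complex whose graph has no clique with $m+1$ vertices. Assume that one of the following holds.
\begin{enumerate}[label=\textup{(\alph*)}]
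\item The mod $2$ van Kampen obstruction to embedding $L$ in $S^{2m-2}$ vanishes.
\item $L$ is flag, and $W_L$ acts properly on a contractible manifold of dimension less than $2m$.
\end{enumerate}
Then for all $i\ge1$,
\[
\frac{b_m(X_{i+1})}{|G_{i+1}|}\le\left(1-\frac1{2^m}\right)\frac{b_m(X_i)}{|G_i|}.
\]
\end{thm}

The prime $2$ plays a real role here: for odd $p$, the mod $p$ version of the Singer conjecture is false for right-angled Coxeter groups \cite{AOS1}.

Theorem~\ref{mainthm} also bounds face numbers. Let $f_j(L)$ be the number of faces of $L$ with $j$ vertices.

\begin{cor} \label{cor:faces}
If $L$ embeds in $S^{2m-2}$ and its graph has no clique with $m+1$ vertices, then $f_m(L)\le2f_{m-1}(L)$. The constant $2$ is optimal.
\end{cor}

This applies to flag complexes and to balanced complexes of dimension $m-1$. The balanced case was conjectured by Kalai, Nevo, and Novik \cite{KNN}. Without the condition on cliques, Adiprasito \cite{Ad} proves $f_m\le(m+1)f_{m-1}$ for piecewise linear embeddings.

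Our method resembles the work of Liu and Mason \cite{LM} on flag $h$-vectors under weak maps of matroids. They compare two complexes related by a surjection by placing an auxiliary object between them. The auxiliary object is easily compared with the source of the surjection. To compare it with the target, they pass to dual spaces, which are spaces of top-dimensional cycles, and determine the image of the dual map. Our argument for the covering map $X_{i+1}\to X_i$ has a similar shape. In \cite{LM} the dual map is surjective, which gives a lower bound for the source. Ours turns out to be zero, which gives an upper bound.

In more detail, our auxiliary object is a local system of rank $2^m$ on $X_i$, with $m$ indeterminates for each wall. We show that no nonzero $m$-cycle of $X_i$ lifts to it. If a cycle lifts, then either hypothesis of Theorem~\ref{mainthm} forces a weighted sum of the squares of its coefficients to vanish. The weights are linearly independent over the subfield of squares, so the cycle is zero. This last step is the anisotropy idea of Papadakis and Petrotou \cite{PP}; see also \cite{KX}. Since the rank $2^m$ does not depend on $i$, a fixed fraction of the homology is lost at each level of the tower.

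\section{Coxeter Group Preliminaries} \label{sec:prelim}

We refer to \cite{D} for background on Coxeter groups and their $\ell^2$-homology. Simplicial complexes are finite and contain the empty face. The vertex set $V$ of $L$ carries a fixed linear order. For $T\subseteq V$, the induced subcomplex on $T$ is $L_T$. We write $\st(v)$ for the set consisting of $v$ and its neighbors. A \emph{homology sphere} is a pure complex in which the link of every face, including the empty face, has the $\F_2$-homology of a sphere of the same dimension as that link.

\begin{definition}
The group $W_L$ has generators $s_v$ for $v\in V$, with relations $s_v^2=1$ for all $v$ and $s_us_v=s_vs_u$ for all edges $\{u,v\}$. Let $N_0=W_L$, and let $N_{i+1}$ be the subgroup generated by the squares of the elements of $N_i$. Set $G_i=G_i(L)=W_L/N_i$.
\end{definition}

Each $N_i/N_{i+1}$ is a finite elementary abelian $2$-group, and $G_1=(\Z/2)^V$. From now on $i\ge1$, so that $G_i$ maps onto $(\Z/2)^V$. For $T\subseteq V$, let $\langle T\rangle$ be the subgroup of $G_i$ generated by $\{s_v\}_{v\in T}$, and let $R_T$ be the kernel of $G_i\to(\Z/2)^T$. If $F$ is a face, then $\langle F\rangle\cong(\Z/2)^F$, and $R_F$ contains exactly one element of each coset $g\langle F\rangle$.

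\begin{definition}
The cube complex $X_i=X_i(L)$ has vertex set $G_i$, and one $|F|$-dimensional cube for each coset $g\langle F\rangle$ with $F\in L$. We set
\[
\beta_j(L)=\limsup_{i\to\infty}\frac{b_j(X_i)}{|G_i|},
\]
and call $L$ \emph{negligible} if $\beta_j(L)=0$ for all $j$.
\end{definition}

Every vertex link of $X_i$ is a copy of $L$. If $L$ is flag, then $N_i$ is torsion-free and $X_i$ is the quotient of the Davis complex by $N_i$. In that case $X_i$ is aspherical with fundamental group $N_i$.

\begin{proposition} \label{prop:retract}
Let $T,T'\subseteq V$.
\begin{enumerate}
\item $\langle T\rangle\cong G_i(L_T)$.
\item $\langle T\rangle\cap\langle T'\rangle=\langle T\cap T'\rangle$.
\end{enumerate}
\end{proposition}

\begin{proof}
Every homomorphism respects the series of subgroups generated by squares. Killing the generators outside $T$ gives a left inverse of $W_{L_T}\to W_L$, and hence of $G_i(L_T)\to G_i(L)$. This proves (1). It also gives an endomorphism $\rho_T$ of $G_i$ that retracts it onto $\langle T\rangle$. If $g\in\langle T\rangle\cap\langle T'\rangle$, then $g=\rho_T\rho_{T'}(g)=\rho_{T\cap T'}(g)$, which proves (2).
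\end{proof}

\begin{proposition} \label{prop:luck}
If $L$ is flag, then $b_j^{(2)}(W_L)\le\beta_j(L)$ for all $j$.
\end{proposition}

\begin{proof}
The standard reflection representation of $W_L$ is faithful, and its image consists of integer matrices congruent to the identity modulo $2$. By induction, the matrices of $N_i$ are congruent to the identity modulo $2^{i+1}$. Hence $\bigcap_iN_i=1$. L\"uck's theorem \cite{Lu} says that the $\ell^2$-Betti numbers of a finite complex are the limits of the normalized rational Betti numbers along any chain of finite-index normal subgroups with trivial intersection. Thus
\[
b_j^{(2)}(W_L)=\lim_{i\to\infty}\frac{\dim H_j(X_i;\mathbb{Q})}{|G_i|}.
\]
Rational Betti numbers are at most those over $\F_2$.
\end{proof}

The next statement is the mod $2$ form of two standard tools from \cite{DO1}.

\begin{proposition} \label{prop:delete}
Let $L$ and $L'$ be flag complexes.
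\begin{enumerate}
\item If $L$ is negligible, then so is the join $L*L'$.
\item If $\lk_L(v)$ is negligible, then $\beta_j(L)=\beta_j(L_{V\setminus v})$ for all $j$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) We have $G_i(L*L')=G_i(L)\times G_i(L')$ and $X_i(L*L')=X_i(L)\times X_i(L')$. The ratios $b_j(X_i(L'))/|G_i(L')|$ are at most $f_j(L')$, so the K\"unneth formula gives the claim.

(2) By Prop.~\ref{prop:retract}(1), the cubes $g\langle F\rangle$ with $v\notin F$ form $|G_i|/|G_i(L_{V\setminus v})|$ disjoint copies of $X_i(L_{V\setminus v})$. Since $L$ is flag, $\lk_L(v)$ is an induced subcomplex. So the relative chain complex is, up to a shift, the sum of $|G_i|/(2|G_i(\lk_L(v))|)$ copies of the chain complex of $X_i(\lk_L(v))$. Its homology has dimension $o(|G_i|)$, and the long exact sequence finishes the proof.
\end{proof}

\section{The van Kampen Obstruction}

In this section coefficients lie in a field of characteristic $2$. A family $(y_B)$ indexed by the $r$-subsets of an ordered set is a \emph{cycle} if $\sum_{B\supseteq E}y_B=0$ for every $(r-1)$-subset $E$. For $A=\{a_1<\dots<a_r\}$ and $B=\{b_1<\dots<b_r\}$, we write $A\prec B$ if
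\[
a_1<b_1<a_2<b_2<\dots<a_r<b_r.
\]
By convention $\emptyset\prec\emptyset$.

\begin{definition} \label{def:vk}
A \emph{van Kampen cycle} of $L$ is a symmetric matrix $(Z_{A,B})$, indexed by the $m$-subsets of $V$, whose rows are cycles and which has $Z_{A,B}=0$ unless $A$ and $B$ are disjoint faces of $L$. We say that \emph{the mod $2$ van Kampen obstruction to embedding $L$ in $S^{2m-2}$ vanishes} if every van Kampen cycle satisfies
\[
\sum_{A\prec B}Z_{A,B}=0.
\]
\end{definition}

All of these conditions are linear and defined over $\F_2$, so the choice of field does not matter. For $m\ge2$ and $\dim L\le m-1$, this is the usual definition. Indeed, van Kampen cycles are the $(2m-2)$-cycles of the unordered deleted product of $L$, and the sum evaluates the crossing cocycle obtained by placing $V$ on the moment curve in $\mathbb{R}^{2m-2}$. Van Kampen's theorem says that the obstruction vanishes if $L$ embeds in $\mathbb{R}^{2m-2}$, or equivalently in $S^{2m-2}$; see \cite{FKT}. For $m=1$, a complex in $S^0$ has no nonzero van Kampen cycles, so the same conclusion holds.

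We need the corresponding fact for homology spheres. It follows from a standard Smith theory argument, which we include.

\begin{proposition} \label{prop:sphere}
If $L$ is a subcomplex of a homology sphere $S$ of dimension $2m-2$, then the obstruction in Definition~\ref{def:vk} vanishes.
\end{proposition}

\begin{proof}
Let $D$ be the deleted join of $S$, whose faces are the pairs $(A,B)$ of disjoint faces of $S$. Filter its reduced chain complex by $|A|$. The summand of the associated graded complex indexed by $A$ is a shift of the reduced chain complex of $S$ with the vertices of $A$ deleted. For $A\ne\emptyset$ this is acyclic by Alexander duality. Thus $D$ has the homology of $S$, and $H_j(D)=0$ for $j\ge2m-1$.

Let $C$ be the unreduced chain complex of $D$, and let $C^+$ be the subcomplex fixed by the involution $(A,B)\mapsto(B,A)$. Adding a chain to its image under the involution gives an exact sequence $0\to C^+\to C\to C^+\to0$. Hence $H_{j+1}(C^+)\to H_j(C^+)$ is surjective for $j\ge2m-1$, and descending induction gives $H_{2m-1}(C^+)=0$. So every van Kampen cycle is a linear combination of boundaries of chains $(A,B)+(B,A)$ with $|A|+|B|=2m+1$.

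Read such a pair, in the order of $V$, as a word in two letters. The sum in Definition~\ref{def:vk}, evaluated on the boundary, counts the positions whose deletion leaves an alternating word. If the word is alternating, these are its two ends. If it has exactly one pair of equal adjacent letters, they are the two positions of that pair. Otherwise there are none. The count is even in each case.
\end{proof}

The following lemma lets us compute such sums one vertex at a time.

\begin{lem} \label{lem:interlace}
Let $r\ge1$, and let $(T_{A,B})$ be a matrix indexed by the $r$-subsets of a finite ordered set, whose rows are cycles. Suppose that $T_{A,B}=T_{B,A}$ when $|A\cap B|=1$, and that $T_{A,B}=0$ when $|A\cap B|\ge2$. Then
\[
\sum_{A\prec B}(T_{A,B}+T_{B,A})=\sum_v\ \sum_{A'\prec B'}T_{A'\cup v,\,B'\cup v},
\]
where $A'$ and $B'$ range over $(r-1)$-subsets not containing $v$.
\end{lem}

\begin{proof}
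Fix $A=\{a_1<\dots<a_r\}$. Add the equations $\sum_{B\supseteq E}T_{A,B}=0$ over all $E$ consisting of one element from each interval $[a_j,a_{j+1})$, $1\le j<r$. A set $B$ with two elements in one of these intervals appears twice or not at all. What remains is the sum of $T_{A,B}$ over the sets $B$ satisfying one of
\begin{gather}
a_1\le b_1<a_2\le b_2<\dots<a_r\le b_r, \label{eq:I}\\
b_1<a_1\le b_2<a_2\le\dots\le b_r<a_r. \label{eq:II}
\end{gather}
This sum is therefore zero. Now add over all $A$.

The disjoint pairs contribute the left side of the lemma, and the pairs with $|A\cap B|\ge2$ contribute nothing. Suppose $A=A'\cup v$ and $B=B'\cup v$, with $A'$ and $B'$ disjoint. Then \eqref{eq:I} holds exactly when $A'\prec B'$ and an even number of elements of $A'\cup B'$ precede $v$. Likewise, \eqref{eq:II} holds exactly when $B'\prec A'$ and an odd number precede $v$. Exchanging $A$ and $B$ in the second case, we see that these pairs contribute the right side.
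\end{proof}

\section{Order Complexes} \label{sec:order}

In this section we assume Theorem~\ref{mainthm} and deduce the other results of the introduction. Nothing here is used in the later sections. Note that the conclusion of Theorem~\ref{mainthm} implies $\beta_m(L)=0$.

\begin{definition}
Write $\Delta(P)$ for the order complex of a finite poset $P$. We call $P$ \emph{cellular} if $\Delta(P_{<x})$ is a homology sphere for every $x\in P$. In this case we set $\rk(x)=\dim\Delta(P_{<x})+2$. The \emph{rank} of $P$ is the largest rank of an element, and $P_{\mathrm{odd}}$ is the subposet of elements of odd rank.
\end{definition}

Minimal elements have rank $1$, and rank strictly increases along chains. The poset of cells of a regular CW complex is cellular, and its order complex is the barycentric subdivision. If $\Delta(P)$ is a homology sphere of dimension $d-1$, then $P$ is cellular of rank $d$, because $\Delta(P_{<x})$ is the link of a maximal chain of $P_{\ge x}$.

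The deletion of vertices in the next proof follows the approach of \cite{DO2,AOS2}. The new ingredient is the vanishing in degree $(d+1)/2$ when $d$ is odd.

\begin{thm} \label{thm:poset}
Let $P$ be a cellular poset of rank $d\ge1$.
\begin{enumerate}
\item $\beta_j(\Delta(P))=\beta_j(\Delta(P_{\mathrm{odd}}))$ for all $j$.
\item If $\Delta(P)$ is a homology sphere, then $\beta_j(\Delta(P))=0$ for all $j\ne d/2$.
\end{enumerate}
\end{thm}

\begin{proof}
We prove both parts together by induction on $d$.

(1) Delete the elements of even rank one at a time, in order of decreasing rank. When $x$ is deleted, all of $P_{<x}$ is still present, so the link of $x$ is the join of $\Delta(P_{<x})$ with another order complex. The poset $P_{<x}$ has odd rank less than $d$, so $\Delta(P_{<x})$ is negligible by the inductive hypothesis. By Prop.~\ref{prop:delete}, the deletion changes no $\beta_j$.

(2) Each $X_i(\Delta(P))$ is a closed $\F_2$-homology manifold of dimension $d$. By Poincar\'e duality it is enough to treat $j>d/2$. Chains in $P_{\mathrm{odd}}$ have at most $\lceil d/2\rceil$ elements, so (1) settles the case $j>\lceil d/2\rceil$. The remaining case is $d=2j-1$. Then $\Delta(P_{\mathrm{odd}})$ has no clique with $j+1$ vertices, and it lies in a homology sphere of dimension $2j-2$. By Prop.~\ref{prop:sphere} and Theorem~\ref{mainthm}(a), $\beta_j(\Delta(P_{\mathrm{odd}}))=0$.
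\end{proof}

\begin{proof}[Proof of Theorem~\ref{summarythm}]
By Prop.~\ref{prop:luck}, we may work with $\beta_j$ in place of $b_j^{(2)}$. Parts (1) and (2) follow directly from Theorem~\ref{mainthm}, and the second statement of (3) follows from Theorem~\ref{thm:poset}(2).

For the first statement of (3), let $L=\Delta(P)$ with $P$ cellular of rank $m$, and let $W_L$ act properly on a contractible $n$-manifold $Y$. Choose $x$ of rank $m$. The complex $X_1(\Delta(P_{<x}))$ is aspherical and has nonzero homology in degree $m-1$. Its fundamental group is a torsion-free subgroup of $W_L$, and so acts freely on $Y$. Hence $n\ge m-1$.

Now let $j>n/2$. Then $j\ge\lceil m/2\rceil$, so $\Delta(P_{\mathrm{odd}})$ has no clique with $j+1$ vertices. Its Coxeter group is a subgroup of $W_L$, so it acts properly on $Y$. Theorem~\ref{thm:poset}(1) and Theorem~\ref{mainthm}(b) give $\beta_j(L)=\beta_j(\Delta(P_{\mathrm{odd}}))=0$.
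\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:faces}]
The complex $X_i$ has $2^{-j}f_j(L)|G_i|$ cubes of dimension $j$, and none of dimension above $m$. Thus
\[
2^{-m}f_m(L)-2^{-(m-1)}f_{m-1}(L)\le\beta_m(L)=0.
\]
For optimality, take the join of a two-point set with $m-1$ sets of $k$ points. It is flag, and it embeds in the join of $S^0$ with $m-1$ circles, which is $S^{2m-2}$. It has $f_m=2k^{m-1}$ and $f_{m-1}=k^{m-1}+2(m-1)k^{m-2}$, and the ratio tends to $2$.
\end{proof}

\section{The Cycle Space}

For the rest of the paper, $L$ is a complex whose graph has no clique with $m+1$ vertices. Let $K$ be a field of characteristic $2$. A \emph{module} is a finite-dimensional representation of $W_L$ over $K$.

\begin{definition}
The \emph{cycle space} $\Phi(M)$ of a module $M$ consists of the families $(\omega_F)$ of elements of $M$, indexed by the $m$-subsets of $V$, such that
\begin{enumerate}
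\item $\omega_F=0$ if $F\notin L$,
\item $s_v\omega_F=\omega_F$ for all $v\in F$,
\item $\sum_{F\supseteq E}\omega_F=0$ for every $(m-1)$-subset $E$.
\end{enumerate}
\end{definition}

When $M$ is trivial and $L$ is a rank-selected order complex of a geometric lattice, this is the dual space used in \cite{LM}, whose dimension is a flag $h$-number.

\begin{proposition} \label{prop:phi}
The cycle space has the following properties.
\begin{enumerate}
\item If $M$ has a filtration by submodules with quotients $M_1,\dots,M_k$, then $\dim\Phi(M)\le\sum_a\dim\Phi(M_a)$.
\item Let $K^{G_i}$ be the module of functions $G_i\to K$, with $(s_v\phi)(g)=\phi(gs_v)$. Then $\Phi(K^{G_i})=H_m(X_i;K)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) For a submodule $M'\subseteq M$, the kernel of $\Phi(M)\to\Phi(M/M')$ is $\Phi(M')$.

(2) The first two conditions say that $\omega$ assigns a coefficient $\omega_F(g)$ to each $m$-cube $g\langle F\rangle$. The coefficient of $g\langle E\rangle$ in the boundary of this chain is $\sum_{F\supseteq E}\omega_F(g)$. Since $X_i$ has no cubes of dimension $m+1$, its $m$-cycles are its $m$-th homology.
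\end{proof}

\section{Covering Maps and Module Maps}

Fix $i\ge1$, and write $G=G_i$, $G'=G_{i+1}$, and $X=X_i$. We now build the auxiliary object that lies between $K^{G'}$ and $K^G$.

A \emph{wall} of $X$ is a pair $H(g,v)=(v,\,g\langle\st(v)\rangle)$ with $g\in G$ and $v\in V$. Take an indeterminate $t_{j,H}$ for each $1\le j\le m$ and each wall $H$, and from now on let
\[
K=\F_2(t_{j,H}),\qquad\Lambda=K[e_1,\dots,e_m]/(e_1^2,\dots,e_m^2).
\]
Set
\[
\theta_j(g,v)=t_{j,H(g,v)},\qquad\mu(g,v)=\prod_{j=1}^m\bigl(1+\theta_j(g,v)e_j\bigr).
\]
We will repeatedly use the identities
\begin{equation} \label{eq:mu}
\mu(g,v)^2=1,\qquad\theta_j(gs_u,v)=\theta_j(g,v)\quad\text{for }u\in\st(v).
\end{equation}

\begin{definition}
The \emph{auxiliary module} $M$ is the space of functions $G\to\Lambda$, with the action
\begin{equation} \label{eq:action}
(s_v\phi)(g)=\mu(g,v)\,\phi(gs_v).
\end{equation}
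Let $\pi:M\to K^G$ be the map that sets every $e_j$ to $0$.
\end{definition}

The relations of $W_L$ hold by \eqref{eq:mu}, and $\pi$ is a map of modules. We also write $\pi$ for the induced map $\Phi(M)\to\Phi(K^G)$.

\begin{proposition} \label{prop:aux}
We have
\[
\frac{b_m(X_{i+1})}{|G'|}\le\frac{\dim\Phi(M)}{2^m|G|}.
\]
\end{proposition}

\begin{proof}
Pull $\mu$ back to $G'$ and to $W_L$. Let $M'$ be the space of functions $G'\to\Lambda$, with the action \eqref{eq:action}. We describe $M'$ in two ways.

By \eqref{eq:mu}, the product of the values of $\mu$ along a word is unchanged by the relations of $W_L$. So there is a function $\lambda:W_L\to\Lambda$ with $\lambda(1)=1$ and $\lambda(ws_v)=\lambda(w)\mu(w,v)$. Since $\mu(nw,v)=\mu(w,v)$ for $n\in N_i$, we have $\lambda(nw)=\lambda(n)\lambda(w)$ for such $n$. Every value of $\lambda$ has square $1$, so $\lambda$ is trivial on $N_{i+1}$ and descends to $G'$. Multiplication by $\lambda$ carries the action \eqref{eq:action} to the untwisted action $(s_v\phi)(g)=\phi(gs_v)$. Hence $M'$ is isomorphic to the sum of $2^m$ copies of $K^{G'}$, and
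\[
\dim\Phi(M')=2^mb_m(X_{i+1}).
\]

On the other hand, $Q=N_i/N_{i+1}$ acts on $M'$ by left translation. This action commutes with $W_L$ and makes $M'$ a free $K[Q]$-module. Summing over the fibers of $G'\to G$ identifies $K\otimes_{K[Q]}M'$ with $M$. As $Q$ is a $2$-group, $K[Q]$ has a chain of ideals with $|Q|$ successive quotients, each the trivial representation. Tensoring with $M'$ gives a filtration of $M'$ with $|Q|$ quotients isomorphic to $M$. By Prop.~\ref{prop:phi}(1), $\dim\Phi(M')\le|Q|\dim\Phi(M)$. Since $|G'|=|Q||G|$, the result follows.
\end{proof}

\begin{cor} \label{cor:reduction}
If the map $\pi:\Phi(M)\to\Phi(K^G)$ is zero, then the inequality of Theorem~\ref{mainthm} holds.
\end{cor}

\begin{proof}
Let $M_0$ be the kernel of $M\to K^G$. The hypothesis says that $\Phi(M)=\Phi(M_0)$. A maximal chain of ideals of $\Lambda$ gives a filtration of $M_0$ with $2^m-1$ quotients, each isomorphic to $K^G$. So $\dim\Phi(M)\le(2^m-1)b_m(X)$ by Prop.~\ref{prop:phi}. Now apply Prop.~\ref{prop:aux}.
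\end{proof}

It remains to show that, under either hypothesis of Theorem~\ref{mainthm}, no nonzero $m$-cycle of $X$ lifts to $\Phi(M)$.

\section{Proof of the Main Theorem}

For $z\in\Phi(K^G)$, define
\[
q(z)=\sum_{(v_1,\dots,v_m)}\ \sum_{g\in R_F}z_F(g)^2\,\theta_1(g,v_1)\cdots\theta_m(g,v_m).
\]
The outer sum is over all orderings of all faces $F=\{v_1,\dots,v_m\}$ with $m$ vertices. We show that $q$ vanishes only at $0$, and then that it vanishes on the image of $\pi$.

\begin{proposition} \label{prop:aniso}
If $q(z)=0$, then $z=0$.
\end{proposition}

\begin{proof}
Each product $\theta_1(g,v_1)\cdots\theta_m(g,v_m)$ is a squarefree monomial in the indeterminates. It determines the sequence $(v_1,\dots,v_m)$ and the cosets $g\langle\st(v_j)\rangle$. Since there is no clique with $m+1$ vertices, $\bigcap_j\st(v_j)=F$. By Prop.~\ref{prop:retract}(2), the intersection of these cosets is $g\langle F\rangle$, which determines $g\in R_F$. So the monomials in the sum are distinct. Distinct squarefree monomials are linearly independent over the subfield of squares of $K$, so every $z_F(g)$ is zero.
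\end{proof}

Both remaining arguments use the same bilinear forms on $\Lambda$. For $0\le r\le m$, let $\tau_r(a)$ be the coefficient of $e_1\cdots e_r$ in $a\in\Lambda$. For $r\ge1$, write $a\equiv a'+a''e_r$ modulo $(e_{r+1},\dots,e_m)$, where $a'$ and $a''$ involve only $e_1,\dots,e_{r-1}$, and define
\[
\sigma_r(a,b)=\tau_{r-1}(a'b'').
\]

\begin{lem} \label{lem:sigma}
Let $a,b\in\Lambda$ and $\mu=\prod_j(1+t_je_j)$ with $t_j\in K$. Then for $1\le r\le m$,
\begin{enumerate}
\item $\sigma_r(a,b)+\sigma_r(b,a)=\tau_r(ab)$,
\item $\sigma_r(\mu a,\mu b)=\sigma_r(a,b)+t_r\,\tau_{r-1}(ab)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) follows from $(ab)''=a'b''+a''b'$. For (2), we have $(\mu a)'=\mu'a'$, $(\mu b)''=\mu'(b''+t_rb')$, and $(\mu')^2=1$.
\end{proof}

\begin{proposition} \label{prop:a}
Under hypothesis \textup{(a)} of Theorem~\ref{mainthm}, $q(\pi\omega)=0$ for all $\omega\in\Phi(M)$.
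\end{proposition}

\begin{proof}
By the definition of $\Phi(M)$, each $\omega_F$ is a function $G\to\Lambda$ with
\begin{equation} \label{eq:flat}
\omega_F(gs_v)=\mu(g,v)\,\omega_F(g)\qquad\text{for }v\in F.
\end{equation}
In particular, $\omega_F(g)\omega_{F'}(g)$ is unchanged by $g\mapsto gs_v$ whenever $v\in F\cap F'$.

Let $0\le r\le m$. For an ordered face $C=(v_{r+1},\dots,v_m)$, put $c(g)=\prod_{j>r}\theta_j(g,v_j)$. Define
\[
S_r=\sum_C\ \sum_{A\prec B}\ \sum_{g\in R_C}c(g)\,\tau_r\bigl(\omega_{A\cup C}(g)\,\omega_{B\cup C}(g)\bigr),
\]
where $C$ ranges over all such ordered faces, and $A$ and $B$ range over $r$-subsets of $V\setminus C$. Then $S_0=q(\pi\omega)$.

At the other end, $S_m=\sum_{A\prec B}Z_{A,B}$, where
\[
Z_{A,B}=\sum_{g\in G}\tau_m\bigl(\omega_A(g)\omega_B(g)\bigr).
\]
This matrix is symmetric and its rows are cycles. If $v\in A\cap B$, then the terms for $g$ and $gs_v$ cancel, so $Z_{A,B}=0$. Thus $Z$ is a van Kampen cycle, and $S_m=0$ by hypothesis.

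We finish by showing that $S_r=S_{r-1}$ for $r\ge1$. Fix $C=(v_{r+1},\dots,v_m)$. For $r$-subsets $A$ and $B$ of $V\setminus C$, let
\[
T_{A,B}=\sum_{g\in R_C}c(g)\,\sigma_r\bigl(\omega_{A\cup C}(g),\,\omega_{B\cup C}(g)\bigr).
\]
The rows of $T$ are cycles. By Lemma~\ref{lem:sigma}(1), the contribution of $C$ to $S_r$ is $\sum_{A\prec B}(T_{A,B}+T_{B,A})$.

Suppose that $v\in A\cap B$. We claim that
\begin{equation} \label{eq:T}
T_{A,B}=\sum_{g\in R_{C\cup v}}c(g)\,\theta_r(g,v)\,\tau_{r-1}\bigl(\omega_{A\cup C}(g)\,\omega_{B\cup C}(g)\bigr).
\end{equation}
We may assume that $A\cup C$ and $B\cup C$ are faces, since otherwise both sides are zero. Then $v$ is adjacent to every vertex of $C$, so $c(gs_v)=c(g)$ by \eqref{eq:mu}. The set $R_C$ is the disjoint union of $R_{C\cup v}$ and $R_{C\cup v}s_v$. Adding the terms for $g$ and $gs_v$, and using \eqref{eq:flat} and Lemma~\ref{lem:sigma}(2), we obtain \eqref{eq:T}.

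Formula \eqref{eq:T} is symmetric in $A$ and $B$. If $A\cap B$ contains a second vertex $u$, then $g\mapsto gs_u$ preserves $R_{C\cup v}$ and each summand of \eqref{eq:T}, so $T_{A,B}=0$. Hence Lemma~\ref{lem:interlace} applies. By \eqref{eq:T}, its right side is the total contribution to $S_{r-1}$ of the ordered faces $(v,v_{r+1},\dots,v_m)$. Summing over $C$ gives $S_r=S_{r-1}$.
\end{proof}

For hypothesis (b), we run the same recursion with Steenrod's products $\cup_p$ in place of Lemma~\ref{lem:interlace}. Let $\Fr$ denote the map on homology or cohomology induced by the additive map $x\mapsto x^2$ of $K$.

\begin{lem} \label{lem:steenrod}
Let a group $N$ act freely and properly on a contractible manifold $Y$ of dimension less than $2m$. Let $\theta_1,\dots,\theta_m\in\operatorname{Hom}(N,K)=H^1(Y/N;K)$, and let $\gamma\in N$ act on $\Lambda$ by multiplication by $\chi(\gamma)=\prod_j(1+\theta_j(\gamma)e_j)$. If $z\in H_m(Y/N;K)$ is the image of a class in $H_m(Y/N;\Lambda)$ under $\tau_0$, then
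\[
\langle\theta_1\cup\dots\cup\theta_m,\ \Fr z\rangle=0.
\]
\end{lem}

\begin{proof}
We may assume that $Y$ has no boundary and has dimension $m+k$ with $0\le k<m$. Poincar\'e duality identifies $H_m$ with the compactly supported cohomology $H^k_c$, naturally in the local coefficient system \cite{Sp}. No orientation is needed in characteristic $2$. So it suffices to show that
\[
\theta_1\cup\dots\cup\theta_m\cup\Fr(\tau_0u)=0\quad\text{in }H_c^{m+k}(Y/N;K)
\]
for every $u\in H^k_c(Y/N;\Lambda)$.

Represent $u$ by a $\Lambda$-valued singular cocycle on $Y$ with $u(\gamma\xi)=\chi(\gamma)u(\xi)$ for all simplices $\xi$. We take it to vanish on simplices that miss the preimage of some compact subset of $Y/N$. All the products below inherit this support condition.

For a bilinear form $B$ on $\Lambda$ and an integer $p$, let $B_p$ be the $K$-valued cochain $u\cup_pu$ of degree $2k-p$, with coefficients paired by $B$. We use the following properties of these products \cite{St}.
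\begin{itemize}
\item $B_p(\xi)$ is a sum of terms $B(u(\xi'),u(\xi''))$, over pairs of faces of $\xi$ that are specified by their positions in $\xi$.
\item $B_p=0$ for $p<0$, and $B_k(\xi)=B(u(\xi),u(\xi))$.
\item $\delta B_{p+1}=(B+B^\top)_p$, where $B^\top(a,b)=B(b,a)$.
\end{itemize}
Let $c_{r,p}$ be the cochain $B_p$ for the symmetric form $B(a,b)=\tau_r(ab)$. It is a cocycle, and it is $N$-invariant because $\chi(\gamma)^2=1$. So it defines a compactly supported class $[c_{r,p}]$ on $Y/N$. We have $[c_{0,k}]=\Fr(\tau_0u)$ and $c_{m,k-m}=0$.

For $r\ge1$, let $y=(\sigma_r)_{p+1}$. Lemma~\ref{lem:sigma} gives
\[
\delta y=c_{r,p},\qquad y(\gamma\xi)=y(\xi)+\theta_r(\gamma)\,c_{r-1,p+1}(\xi).
\]
Since the action is free, there is a $0$-cochain $f:Y\to K$ with $f(\gamma x)=f(x)+\theta_r(\gamma)$. Its coboundary is invariant and represents $\theta_r$. The cochain $y+f\cup c_{r-1,p+1}$ is then invariant, and its coboundary is $c_{r,p}+\delta f\cup c_{r-1,p+1}$. Therefore
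\[
[c_{r,p}]=\theta_r\cup[c_{r-1,p+1}].
\]
Applying this $m$ times gives $0=[c_{m,k-m}]=\theta_m\cup\dots\cup\theta_1\cup\Fr(\tau_0u)$.
\end{proof}

\begin{proposition} \label{prop:b}
Under hypothesis \textup{(b)} of Theorem~\ref{mainthm}, $q(\pi\omega)=0$ for all $\omega\in\Phi(M)$.
\end{proposition}

\begin{proof}
Let $\mathbb{T}$ be a torus with one circle factor for each wall, and let $x_H\in H^1(\mathbb{T};K)$ be the standard generators. For $F\in L$ and $g\in R_F$, identify the cube $g\langle F\rangle$ with $[0,1]^F$, with $g$ at the origin. Wrap its $v$-th coordinate around the circle of $H(g,v)$, for each $v\in F$. These maps agree on common faces, so they define a map $X\to\mathbb{T}$. The pullback of $\sum_Ht_{j,H}x_H$ is the class $\theta_j\in H^1(X;K)$ whose value on the edge $\{g,gs_v\}$ is $\theta_j(g,v)$. Each $m$-cube maps with degree one onto a coordinate subtorus. Computing the cup product in $\mathbb{T}$, we find that
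\[
q(z)=\langle\theta_1\cup\dots\cup\theta_m,\ \Fr z\rangle
\]
for all $z\in H_m(X;K)$.

Next, consider the local system on $X$ with fiber $\Lambda$ at each vertex, in which transport along $\{g,gs_v\}$ is multiplication by $\mu(g,v)$. Its monodromy is $\gamma\mapsto\prod_j(1+\theta_j(\gamma)e_j)$. By \eqref{eq:flat}, an element $\omega\in\Phi(M)$ assigns a flat section to each $m$-cube, and the boundary of this chain is zero. So $\omega$ is a class in $H_m(X;\Lambda)$, and its image under $\tau_0$ is $\pi\omega$.

Finally, let $Y$ be the contractible manifold of hypothesis (b). The torsion-free group $N_i$ acts freely on $Y$, and $Y/N_i$ is homotopy equivalent to $X$, because both are aspherical with fundamental group $N_i$. Lemma~\ref{lem:steenrod} now gives $q(\pi\omega)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
By Props.~\ref{prop:a} and~\ref{prop:b}, $q$ vanishes on the image of $\pi:\Phi(M)\to\Phi(K^G)$. By Prop.~\ref{prop:aniso}, this image is zero. Corollary~\ref{cor:reduction} gives the inequality.
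\end{proof}

This also completes the proofs of Theorem~\ref{summarythm}, Corollary~\ref{cor:faces}, and Theorem~\ref{thm:poset}.

\end{document}
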